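# Scattering does not imply strong scattering

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a topological dynamical system that is weakly disjoint from every minimal system, but not from every transitive system with an invariant measure of full support. This settles a problem raised by Huang and Ye in 2002. The example comes from an extremely amenable monothetic Polish group with a continuous, weakly mixing, measure-preserving action on a nontrivial compact space. The same construction gives, in every countably infinite abelian group, a set all of whose translates are sets of topological recurrence and none of whose translates is a set of measurable recurrence.

## 1. Introduction

A *system* $(X,T)$ is a homeomorphism of a compact metric space. Write
$$N(U,V)=\{n\in\mathbb Z: U\cap T^{-n}V\ne\emptyset\}.$$
The system is *transitive* if $N(U,V)$ contains a positive integer for all nonempty open $U,V$. Two systems are *weakly disjoint* if their product is transitive. An *E-system* is a transitive system with an invariant probability measure of full support. A system is

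- *strongly scattering* if it is weakly disjoint from all E-systems;
- *scattering* if it is weakly disjoint from all minimal systems;
- *weakly scattering* if it is weakly disjoint from all minimal equicontinuous systems.

Allowing non-invertible test systems changes nothing, as one sees by passing to natural extensions. One has
$$\text{weak mixing}\Rightarrow\text{strong scattering}\Rightarrow\text{scattering}\Rightarrow\text{weak scattering}.$$

### Previous results

Blanchard, Host and Maass [3] introduced scattering and showed that it is equivalent to weak mixing for minimal systems. Akin and Glasner [2] proved that in general it is strictly weaker. Huang and Ye [14] constructed a strongly scattering system that is not weakly mixing. The problem of whether scattering, or even weak scattering, implies strong scattering goes back to [14]; see also [5]. It is recorded as open in [1, §§2.1 and 3.1].

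The problem concerns sets of recurrence. Let $\Gamma$ be a countable abelian group. A set $S\subset\Gamma\setminus\{0\}$ is a *set of topological recurrence* if, in every minimal $\Gamma$-system, every nonempty open $W$ meets $T^{-s}W$ for some $s\in S$. It is a *set of measurable recurrence* if, in every probability-preserving $\Gamma$-system, every set $W$ of positive measure meets some $T^{-s}W$, $s\in S$, in positive measure. The following separations were known.

- Kříž [16] found a set of topological recurrence in $\mathbb Z$ that is not a set of measurable recurrence.
- Griesmer [12] found a set in $\bigoplus_{\mathbb N}\mathbb Z/2$ that is not a set of measurable recurrence, although all its translates are sets of topological recurrence.
- In $\mathbb Z$, Griesmer [13] found a Bohr dense set with no measurably recurrent translate. Bohr denseness gives recurrence of all translates for rotations, rather than for all minimal systems.
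- The preprint [19] proves the chromatic estimate needed for the approach of [12] in odd characteristic. It also announces the analogue of Kříž's theorem for all countably infinite abelian groups.

A single such set does not settle the scattering problem. One needs a system in which *every* translate of *every* $N(U,V)$ is topologically recurrent.

### New results

A system is *uniformly rigid* if $T^{n_j}\to\mathrm{id}$ uniformly for some $n_j\to\infty$. It is *proximal* if all pairs of points are proximal. A transitive system is *almost equicontinuous* if it has an equicontinuity point.

**Theorem A.** *There is a scattering system that is not strongly scattering. It can be chosen to be a subshift of $\{0,1\}^{\mathbb Z}$. Alternatively, it can be chosen almost equicontinuous, uniformly rigid and proximal. In both cases it fails to be weakly disjoint from an E-system that is weakly mixing, uniformly rigid and proximal.*

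In particular, weak scattering does not imply strong scattering. We do not decide whether weak scattering implies scattering. A counterexample to that implication would answer Katznelson's question on Bohr recurrence [15] negatively.

A topological group is *extremely amenable* if each of its continuous actions on a nonempty compact Hausdorff space has a fixed point.

**Theorem B.** *Let $\Gamma$ be a countably infinite abelian group. There are a nontrivial extremely amenable abelian Polish group $G$, a homomorphism $\iota:\Gamma\to G$ with dense image, and a faithful continuous action of $G$ on a compact metric space $Y$, with the following property. The action preserves a probability measure of full support that is weakly mixing for $\Gamma$.*

Glasner, Tsirelson and Weiss [11] showed that Lévy groups have no such actions. They also observed that some extremely amenable groups do have nontrivial pointwise measure-preserving actions. What matters here is that $G$ is abelian, and monothetic when $\Gamma=\mathbb Z$.

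Write $d^*$ for upper Banach density.

**Theorem C.** *Every countably infinite abelian group $\Gamma$ contains a set $S$ with the following properties.*

1. *For every $m\in\Gamma$, the set $(S+m)\setminus\{0\}$ is a set of topological recurrence and is not a set of measurable recurrence.*
2. *For every $\varepsilon>0$ there is $A\subset\Gamma$ with $d^*(A)>1-\varepsilon$ such that $A+S$ is not piecewise syndetic.*

*If $\Gamma$ has unbounded exponent and $\varepsilon>0$ is given, then $S$ can also be chosen disjoint from $A'-A'$ for some $A'$ with $d^*(A')>\frac12-\varepsilon$.*

The constant $\frac12$ is optimal, since $A'$ is disjoint from $A'+s$ for $s\in S$.

### Method

We use the key idea of Foryś, Huang, Li and Oprocha [8, §5]. At each stage of their construction, the previous function is overlaid with a slowly varying cutoff, and its phase is shifted where the cutoff hides it. This creates a new return time and preserves the earlier uniform almost periods.

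We let a point of a high-dimensional torus control the phase shift. The central limit theorem makes the hidden region small in measure, while a Borsuk–Ulam theorem gives the new return times large chromatic number.

Playing these two theorems against each other is Kříž's idea [16], and a related use of Rokhlin towers appears in [13]. Borsuk–Ulam arguments for extreme amenability were developed in [7, 18]. The passage from extremely amenable monothetic groups to scattering systems follows [2, 10].

## 2. Two lemmas

Let $\mathbb T=\mathbb R/\mathbb Z$ and $e(t)=e^{2\pi it}$. For $t\in\mathbb T$, let $|t|$ be its distance to $0$. For $y\in\mathbb T^d$ put $|y|_1=\sum_j|y_j|$, and let $\mathbf 1=(1,\dots,1)$.

Fix a countably infinite abelian group $\Gamma$. We choose a closed subgroup $K\subset\mathbb T$ as follows.

- If $\Gamma$ has unbounded exponent, let $K=\mathbb T$.
- Otherwise $\Gamma$ is a direct sum of cyclic groups of bounded order, so $\Gamma/p\Gamma$ is infinite for some prime $p$. Let $K=\frac1p\mathbb Z/\mathbb Z$.

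For Theorem A only the case $K=\mathbb T$ is needed.

**Lemma 1.** *Let $\chi:\Gamma\to K^r$, $r\ge0$, be a homomorphism with dense image. Let $\Phi\subset\Gamma$ be finite, $d\ge1$ and $\beta>0$. There is a homomorphism $\alpha:\Gamma\to K^d$ such that $(\chi,\alpha)$ has dense image in $K^{r+d}$ and $|\alpha(x)|_1<\beta$ for all $x\in\Phi$.*

*Proof.* Adding one coordinate at a time, with $\beta/d$ in place of $\beta$, reduces the lemma to $d=1$.

If $K=\mathbb T$, density means that the coordinates are linearly independent over $\mathbb Z$ in the compact dual group $\widehat\Gamma$. For $n\neq0$ and $c\in\widehat\Gamma$, the closed set $\{\alpha:n\alpha=c\}$ has empty interior. Otherwise the $n$-torsion subgroup would be open, hence of finite index, and $\widehat\Gamma$ and $\Gamma$ would have bounded exponent. By Baire's theorem, the characters independent of the coordinates of $\chi$ are dense in $\widehat\Gamma$. Choose one sufficiently close to $0$.

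If $K$ is finite, density means linear independence over $\mathbb F_p$. The homomorphisms $\Gamma\to K$ vanishing on $\Phi$ form an infinite-dimensional vector space, so one of them will do. ∎

We use two standard Borsuk–Ulam theorems.

**(BU1)** Let $w_1,\dots,w_M$ be positive integers, and let $S^{2M+1}\subset\mathbb C^{M+1}$ be the unit sphere. Every continuous map $\Theta:S^{2M+1}\to\mathbb C^M$ satisfying $\Theta_j(e(t)z)=e(w_jt)\Theta_j(z)$ has a zero.

Indeed, $\Theta$ is a section of $\bigoplus_j\mathcal O(w_j)$ over $\mathbb{CP}^M$, and this bundle has top Chern number $\prod_j w_j\neq0$.

**(BU2)** There is no continuous equivariant map from an $(M-1)$-connected $\mathbb Z/p$-complex to $S^{M-1}$ with a free orthogonal $\mathbb Z/p$-action. This is a case of Dold's theorem [4]; see also [17, Chapter 6].

The essential feature of the next lemma is that $M$ does not depend on $d$.

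**Lemma 2.** *For $k\ge1$ and $0<\eta<\frac12$ there is an integer $M$ with the following property. Let $d\geq1$ and $\theta\in K$, and let $O_1,\dots,O_k$ be an open cover of $K^d$. Then there are two points $y,y'$ in the same $O_\kappa$, and $\tau\in K$ with $|\tau|\le2\eta$, such that*
$$y'-y-(\theta+\tau)\mathbf 1$$
*has at most $M$ nonzero coordinates.*

*Proof.* If $K=\mathbb T$, choose a real trigonometric polynomial $P$ with $\int P>0$ and $P(t)<0$ for $|t|\ge\eta$. Let $N$ be its degree and put $M=kN$. If $|K|=p$, put $M=k(p-1)$.

Let $\Sigma$ be the set of $z=(z_0,\dots,z_M)\in S^{2M+1}$ whose coordinates have the form $z_l=|z_l|e(t_l)$ with $t_l\in K$. The group $K$ acts on $\Sigma$ by $z\mapsto e(t)z$.

For $z\in\Sigma$, divide $[0,1)$ into consecutive half-open intervals $I_0,\dots,I_M$ of lengths $|z_0|^2,\dots,|z_M|^2$. Let $s_z:[0,1)\to K$ equal $t_l$ on $I_l$. For $u\in[0,1)$ put
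$$y(z,u)=\Big(s_z\big(\tfrac{j-1+u}{d}\big)\Big)_{j=1}^d\in K^d .$$
This has three properties.

- We have $y(e(t)z,u)=y(z,u)+t\mathbf1$ for $t\in K$.
- The points $y(z,u)$ and $y(z,u')$ differ in at most $M$ coordinates. Indeed, coordinate $j$ can vary only if $(\frac{j-1}d,\frac jd)$ contains one of the $M$ division points.
- If $z^{(n)}\to z$, then $y(z^{(n)},u)\to y(z,u)$ for all but finitely many $u$. Indeed, $s_{z^{(n)}}\to s_z$ pointwise on the interior of each $I_l$.

Take a partition of unity $(\pi_\kappa)$ subordinate to the cover, and set
$$F_\kappa(z)=\int_0^1\pi_\kappa(y(z,u))\,du .$$
These functions are nonnegative and sum to $1$. They are continuous by dominated convergence.

It suffices to find $z$, $\kappa$ and $t,t'\in K$ such that
$$F_\kappa(e(t)z)>0,\qquad F_\kappa(e(t')z)>0,\qquad |t'-t-\theta|\le2\eta. \tag{1}$$
For then $O_\kappa$ contains points $y(z,u)+t\mathbf1$ and $y(z,u')+t'\mathbf 1$, and we take $\tau=t'-t-\theta$.

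Suppose $K=\mathbb T$. By (BU1), the $M$ functions
$$z\mapsto\int_{\mathbb T}F_\kappa(e(t)z)e(-lt)\,dt\qquad(1\le\kappa\le k,\ 1\le l\le N)$$
have a common zero $z$. Choose $\kappa$ so that $h(t)=F_\kappa(e(t)z)$ has positive integral. Since $h$ is real, $\hat h(l)=0$ for $1\le|l|\le N$. Hence, for every $c\in\mathbb T$,
$$\int h(t)P(t-c)\,dt=\int h\cdot\int P>0 .$$
As $h\ge0$, it follows that $h(t)>0$ for some $t$ with $|t-c|<\eta$. Taking $c=0$ and $c=\theta$ gives (1).

Suppose $|K|=p$. Then $\Sigma$ is the join of $M+1$ copies of $K$, so it is $(M-1)$-connected. Consider the equivariant map
$$z\mapsto\Big(F_\kappa(e(t)z)-\frac1p\sum_{c\in K}F_\kappa(e(c)z)\Big)_{\kappa\le k,\ t\in K}.$$
Its values lie in the $M$-dimensional space of real arrays whose sum over $t$ is zero for each $\kappa$. Since $p$ is prime, $K$ acts freely on the unit sphere of this space. By (BU2) the map has a zero $z$. For some $\kappa$, the function $t\mapsto F_\kappa(e(t)z)$ is then a positive constant. So (1) holds with $t=0$ and $t'=\theta$. ∎

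## 3. The hidden phase shift

Let $\Omega=[0,1]^\Gamma$, with the shift $(\sigma^xy)(a)=y(a+x)$. For finite $\Phi\subset\Gamma$, let $\mathcal B_\Phi$ be the family of Borel sets depending only on the coordinates in $\Phi$.

A *model* is a pair $b=(\chi,f)$, where $\chi:\Gamma\to K^r$ is a homomorphism with dense image and $f:K^r\to[0,1]$ is continuous. Put
$$\|x\|_b=\sup_{w\in K^r}|f(w+\chi x)-f(w)| .$$
Let $\mu_b$ be the law in $\Omega$ of the function $x\mapsto f(w+\chi x)$, where $w$ is Haar distributed. This measure is shift invariant. It is ergodic because $\chi$ has dense image.

Fix $g_0\in\Gamma$. Call the model *admissible* if $f(w)f(w+\chi g_0)=0$ for all $w$.

**Proposition 3.** *Let $b$ be an admissible model, let $g\in\Gamma$, and let $\Phi\subset\Gamma$ be a finite set containing $g_0$ and $g$. Let $k\ge1$ and $0<\varepsilon<1$. There are an admissible model $b'$ and a finite set $\Psi\subset\Gamma$ such that:*

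(a) *$\|x\|_{b'}\le\|x\|_b+\varepsilon$ for all $x\in\Phi$;*

(b) *$\mu_{b'}(E)\ge(1-\varepsilon)\mu_b(E)$ for all $E\in\mathcal B_\Phi$;*

(c) *for every $k$-colouring of $\Psi$ there are $x,x'\in\Psi$ of the same colour with $\|x'-x-g\|_{b'}\le\varepsilon$.*

In (c) we allow $x=x'$.

*Proof.* Write $b=(\chi,f)$ and put $\omega(v)=\sup_w|f(w+v)-f(w)|$ for $v\in K^r$. The function $\omega$ is continuous, symmetric and subadditive, and $\omega(0)=0$.

Choose $v\in K^r$ and an integer $q\ge2$ with
$$qv=0,\qquad \tfrac1q\in K,\qquad \omega(v-\chi g)<\varepsilon/4 .$$
If $K=\mathbb T$, this is possible because torsion points are dense. If $|K|=p$, take $v=\chi g$ and $q=p$.

**Step 1: the cutoffs.** Choose a smooth $\psi:\mathbb T\to[0,1]$ with
$$\psi(t)=1\ \text{ for }|t|\le\frac{1-\varepsilon/2}{2q},\qquad \psi(t)=0\ \text{ for }|t|\ge\frac{1-\varepsilon/4}{2q}.$$
Choose a smooth $\rho:[0,\infty)\to[0,1]$ equal to $0$ on $[0,1]$ and to $1$ on $[2,\infty)$. For $s\in\mathbb Z/q$ and $z=|z|e(t)\in\mathbb C$, put
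$$\varphi_s(z)=\rho(|z|)\,\psi(t-s/q).$$
These functions are Lipschitz on $\mathbb C$. Their supports are at pairwise distance at least some $\gamma>0$.

Define $B:K^r\times\mathbb C\to[0,1]$ by
$$B(w,z)=\sum_{s\in\mathbb Z/q}\varphi_s(z)f(w+sv).$$
Thus the phase of $f$ changes by $v$ from one sector to the next, and $B$ vanishes between the sectors. Directly from the definition,
$$B(w,e(1/q)z)=B(w+v,z),\qquad |B(w+w',z)-B(w,z)|\le\omega(w'). \tag{2}$$
There is also $\Lambda\ge1$ such that, for all $w,z,z',\tau$,
$$|B(w,z)-B(w,z')|\le\Lambda|z-z'|,\qquad |B(w,e(\tau)z)-B(w,z)|\le\Lambda|\tau| . \tag{3}$$
The second bound is uniform in $z$, because a rotation changes only the argument of $\psi$.

Finally, $B(w,z)=f(w+sv)$ whenever $z$ lies in the open sector
$$\Delta_s=\Big\{|z|e(t): |z|>2,\ |t-s/q|<\frac{1-\varepsilon/2}{2q}\Big\}.$$

**Step 2: the parameters.** Put $\eta=\varepsilon/(8\Lambda)$. Let $M$ be given by Lemma 2 for $k$ and $\eta$, and put
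$$R=8\pi\Lambda(M+3)/\varepsilon .$$
None of these numbers depends on the dimension $d$, which we choose next. Define
$$\zeta:K^d\to\mathbb C,\qquad\zeta(y)=\frac1R\sum_{j=1}^de(y_j).$$
Then
$$\zeta(y+t\mathbf1)=e(t)\zeta(y),\qquad|\zeta(y)-\zeta(y')|\le\frac{2\pi}R|y-y'|_1. \tag{4}$$

Let $y$ be Haar distributed. If $|K|>2$, the central limit theorem shows that $d^{-1/2}\sum_j e(y_j)$ converges in law to a nondegenerate rotation-invariant Gaussian on $\mathbb C$. So the probability that $\zeta(y)\in\bigcup_s\Delta_s$ tends to $1-\varepsilon/2$. If $|K|=2$, then $q=2$ and $\zeta$ is real, and this probability tends to $1$.

In either case, fix $d$ so that the disjoint open sets $Q_s=\zeta^{-1}(\Delta_s)$ have total measure greater than $1-\varepsilon$. The sets
$$Q_s^\beta=\{y:\ y+y'\in Q_s\text{ for all }y'\in K^d\text{ with }|y'|_1<\beta\}$$
increase to $Q_s$ as $\beta\downarrow0$. Fix $\beta\in(0,1)$ so small that their total measure exceeds $1-\varepsilon$ and $2\pi\beta/R<\gamma$.

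Take $\alpha$ from Lemma 1, and define $b'=(\chi',f')$ by
$$\chi'=(\chi,\alpha),\qquad f'(w,y)=B(w,\zeta(y)).$$

**Step 3: admissibility, (a) and (b).** Suppose that $f'(w,y)$ and $f'(w+\chi g_0,y+\alpha g_0)$ are both positive. By (4), the points $\zeta(y)$ and $\zeta(y+\alpha g_0)$ are at distance less than $\gamma$. So they lie in the support of the same $\varphi_s$. Then $f(w+sv)$ and $f(w+sv+\chi g_0)$ are both positive, a contradiction. Hence $b'$ is admissible.

For $x\in\Phi$, (2)–(4) give
$$|f'(w+\chi x,y+\alpha x)-f'(w,y)|\le\omega(\chi x)+2\pi\Lambda/R\le\|x\|_b+\varepsilon .$$
This is (a).

If $y\in Q_s^\beta$, then
$$f'(w+\chi x,y+\alpha x)=f(w+sv+\chi x)\qquad\text{for all }x\in\Phi .$$
For each such fixed $y$, the point $w+sv$ is Haar distributed when $w$ is. Integrating over $y\in\bigcup_sQ_s^\beta$ gives (b).

**Step 4: proof of (c).** Since $\chi'$ has dense image and $K^d$ is compact, there is a finite $\Psi\subset\Gamma$ such that

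- $\omega(\chi x)<\varepsilon/8$ for all $x\in\Psi$;
- every point of $K^d$ is at $|\cdot|_1$-distance less than $1$ from $\alpha(\Psi)$.

Given a $k$-colouring of $\Psi$, let $O_\kappa$ be the union of the open unit balls around the points $\alpha x$ with $x$ of colour $\kappa$. Apply Lemma 2 with $\theta=1/q$. We obtain $x,x'$ of the same colour and $\tau$ with $|\tau|\le2\eta$, such that $n=x'-x$ satisfies
$$\omega(\chi n)<\varepsilon/4,\qquad|\alpha n-(1/q+\tau)\mathbf1|_1\le M+2 .$$

Fix $(w,y)$ and put $z=\zeta(y)$. By (2)–(4) we have the following chain, with the error of each step bounded on the right:
$$
\begin{aligned}
f'(w+\chi n,y+\alpha n)&\approx B(w,\zeta(y+\alpha n)) &&\quad \varepsilon/4\\
&\approx B(w,e(1/q+\tau)z)&&\quad 2\pi\Lambda(M+2)/R\\
&\approx B(w,e(1/q)z)=B(w+v,z)&&\quad 2\Lambda\eta=\varepsilon/4\\
&\approx B(w+\chi g,z)&&\quad \varepsilon/4\\
&\approx f'(w+\chi g,y+\alpha g)&&\quad 2\pi\Lambda/R .
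\end{aligned}
$$
The bounds sum to $\varepsilon$. Since $(w,y)$ was arbitrary, $\|n-g\|_{b'}\le\varepsilon$. ∎

## 4. The limit and the proof of Theorem B

### 4.1. The induction

By Lemma 1 there is a homomorphism $\chi_1:\Gamma\to K$ with dense image. Choose $g_0$ with $\chi_1g_0\ne0$. Choose a continuous $f_1:K\to[0,1]$ that equals $1$ near $0$ and whose support is disjoint from its translate by $\chi_1g_0$. Then $b_1=(\chi_1,f_1)$ is admissible.

Let $c_0>0$ be the Haar measure of $\{f_1=1\}$. If $K=\mathbb T$, we can make $c_0$ arbitrarily close to $\frac12$ by taking $\chi_1g_0$ close to $\frac12$.

Fix $0<\delta<1$, and put $\varepsilon_i=\delta2^{-i}$ and $\delta_i=\sum_{l\ge i}\varepsilon_l$. Let $g_1,g_2,\dots$ list every element of $\Gamma$ infinitely often. Let $h_1,h_2,\dots$ be a dense sequence in $C(\Omega)$ of functions that each depend on finitely many coordinates.

Suppose $b_i$ has been constructed, and write $\mu_i=\mu_{b_i}$. By the mean ergodic theorem there is a finite nonempty $J_i\subset\Gamma$ such that the averages $\mathcal A_ih=|J_i|^{-1}\sum_{x\in J_i}h\circ\sigma^x$ satisfy
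$$\Big\|\mathcal A_ih_j-\int h_j\,d\mu_i\Big\|_{L^2(\mu_i)}<\frac1i\qquad(j\le i). \tag{5}$$
Choose a finite set $\Phi_i$ containing

- the elements $0$, $g_0$ and $g_i$;
- the coordinates on which $\mathcal A_ih_1,\dots,\mathcal A_ih_i$ depend;
- if $i>1$, the sets $\Phi_{i-1}$ and $\Psi_{i-1}-\Psi_{i-1}-g_{i-1}$.

Apply Proposition 3 to $b_i$ with $g=g_i$, $\Phi=\Phi_i$, $k=i$ and $\varepsilon=\varepsilon_i$. This gives $b_{i+1}$ and $\Psi_i$.

### 4.2. The measure

Let $l\ge i$ and $E\in\mathcal B_{\Phi_i}$. Applying (b) to $E$ and to its complement gives $|\mu_{l+1}(E)-\mu_l(E)|\le\varepsilon_l$. The sets $\Phi_i$ exhaust $\Gamma$, so all finite-dimensional marginals converge in total variation. Their limits define a shift-invariant probability measure $\mu$ on $\Omega$, and
$$|\mu(E)-\mu_i(E)|\le\delta_i,\qquad\mu(E)\ge(1-\delta_i)\mu_i(E)\qquad(E\in\mathcal B_{\Phi_i}). \tag{6}$$

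The measure $\mu$ is ergodic. Indeed, for $i\geq j$, (5) and (6) give
$$\Big\|\mathcal A_ih_j-\int h_j\,d\mu_i\Big\|_{L^2(\mu)}^2\le i^{-2}+4\|h_j\|_\infty^2\delta_i .$$
So $\mathcal A_ih_j\to\int h_j\,d\mu$ in $L^2(\mu)$. If $E$ is invariant, then
$$\int_Eh_j\,d\mu=\int_E\mathcal A_ih_j\,d\mu\longrightarrow\mu(E)\int h_j\,d\mu$$
for every $j$. Hence $1_E$ is constant almost everywhere.

Let $Y=\operatorname{supp}\mu$. Since $\mu_l\to\mu$ weakly, any closed set that has $\mu_l$-measure $1$ for all large $l$ contains $Y$. Admissibility therefore gives
$$y(a)\,y(a+g_0)=0\qquad(y\in Y,\ a\in\Gamma). \tag{7}$$
By (6), the set $D=\{y\in Y:y(0)=1\}$ satisfies
$$\mu(D)\ge(1-\delta)c_0>0. \tag{8}$$

### 4.3. The seminorm

Define
$$\|x\|=\sup_{y\in Y}|y(x)-y(0)|=\sup_{y\in Y,\ a\in\Gamma}|y(a+x)-y(a)| .$$
This function is symmetric and subadditive. By (7) and (8), $\|g_0\|=1$.

Let $x\in\Phi_i$. By (a), the closed set $\{y:|y(x)-y(0)|\le\|x\|_{b_i}+\delta_i\}$ has $\mu_l$-measure $1$ for all $l\ge i$. Thus
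$$\|x\|\le\|x\|_{b_i}+\delta_i\qquad(x\in\Phi_i). \tag{9}$$

**Lemma 4.** *For every finite colouring of $\Gamma$, the set of differences $x'-x$, with $x,x'$ of the same colour, is dense in $(\Gamma,\|\cdot\|)$.*

*Proof.* Suppose there are $k$ colours. Given $g\in\Gamma$ and $\varepsilon>0$, choose $i\ge k$ with $g_i=g$ and $\delta_i<\varepsilon$. By (c), there are $x,x'\in\Psi_i$ of the same colour with $\|x'-x-g\|_{b_{i+1}}\le\varepsilon_i$. Since $x'-x-g\in\Phi_{i+1}$, (9) gives
$$\|x'-x-g\|\le\varepsilon_i+\delta_{i+1}=\delta_i<\varepsilon. \qquad∎$$

### 4.4. Proof of Theorem B

Let $G$ be the Hausdorff completion of $(\Gamma,\|\cdot\|)$, and let $\iota:\Gamma\to G$ be the canonical map. Then $G$ is an abelian Polish group. It is nontrivial because $\|g_0\|=1$.

*The action.* If $\iota x_j\to g$, then $y(a+x_j)$ converges uniformly in $y\in Y$ and $a\in\Gamma$. Call the limit $(gy)(a)$. This defines an action of $G$ on $Y$ that extends the shift. Each $g$ acts as a uniform limit of shifts, so it is continuous and preserves $\mu$. Moreover,
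$$\sup_{y\in Y,\ a\in\Gamma}|(gy)(a)-(g'y)(a)|=\|g-g'\| .$$
Hence the action is jointly continuous and faithful.

*Extreme amenability.* It suffices to show that every minimal continuous action of $G$ on a compact Hausdorff space $Z$ is trivial.

Suppose that $g\in G$ has no fixed point in $Z$. By continuity and compactness, there are a finite open cover $W_1,\dots,W_k$ of $Z$ and a neighbourhood $O$ of $g$ such that $g'W_\kappa\cap W_\kappa=\emptyset$ for all $g'\in O$ and all $\kappa$. Fix $z\in Z$, and colour $x\in\Gamma$ by an index $\kappa$ with $(\iota x)z\in W_\kappa$. No two elements of the same colour have $\iota(x'-x)\in O$. This contradicts Lemma 4.

Thus every $g$ has a fixed point. Its fixed set is closed, and it is invariant because $G$ is abelian. By minimality it is all of $Z$.

*Weak mixing.* A nontrivial continuous character of $G$ would give an action on the circle without fixed points. So $G$ has no such character.

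The representation of $G$ on $L^2(\mu)$ is strongly continuous, as one checks on the dense subspace $C(Y)$. The line spanned by an eigenfunction of $\Gamma$ is therefore $G$-invariant, and $G$ acts on it by a continuous character. This character is trivial, so by ergodicity the eigenfunction is constant. Hence $\mu$ is weakly mixing. ∎

We record two consequences.

**(F1)** *$G$ has no isolated points.* Otherwise $G$ would be a nontrivial discrete abelian group, and so would have a nontrivial continuous character.

**(F2)** *The only minimal subset of $Y$ is $\{\mathbf 0\}$, where $\mathbf 0$ is the zero function.* A closed $\Gamma$-invariant set is $G$-invariant. If it is nonempty, it contains a fixed point. A fixed point is a constant function, and by (7) this constant is $0$.

## 5. Proof of Theorem A

Take $\Gamma=\mathbb Z$. By (F1), $G$ is infinite, so $\iota$ is injective. Thus $(\mathbb Z,\|\cdot\|)$ is a metric space without isolated points. In particular, there are $n_j\to+\infty$ with $\|n_j\|\to0$, and $(Y,\sigma)$ is uniformly rigid.

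Since $\mu$ is weakly mixing and has full support, $Y$ is a weakly mixing E-system. By (F2), the only minimal subset of $Y\times Y$ is $\{(\mathbf0,\mathbf0)\}$. Every $\omega$-limit set in $Y\times Y$ contains this point, so $Y$ is proximal.

Let $\xi:\mathbb Z\to[0,1]$ be any $\|\cdot\|$-continuous function such that
$$\xi(0)=1,\qquad\xi(n)=0\ \text{ whenever }\|n\|\ge\tfrac14. \tag{10}$$
Let $X$ be the closure of $\{\sigma^n\xi:n\in\mathbb Z\}$ in $\Omega$.

**$X$ is scattering.** Let $(Z,T)$ be minimal. Let $U,V\subset X$ and $W,W'\subset Z$ be nonempty open sets.

The map $n\mapsto\sigma^n\xi$ is continuous from $(\mathbb Z,\|\cdot\|)$ to $X$. Choose $a$ with $\sigma^a\xi\in U$. Then $\{n:\sigma^{a+n}\xi\in V\}$ is a nonempty $\|\cdot\|$-open subset of $N(U,V)$.

Next we show that $N(W,W')$ is $\|\cdot\|$-dense. Choose $l$ with $W_0=W\cap T^{-l}W'\ne\emptyset$, and fix $z\in Z$. By minimality, finitely many sets $T^{-j}W_0$ cover $Z$. Colour $x\in\mathbb Z$ by one of these indices $j$ for which $T^{x+j}z\in W_0$. Differences of integers of the same colour lie in $N(W_0,W_0)$, so this set is dense by Lemma 4. Since $l+N(W_0,W_0)\subset N(W,W')$, the latter set is dense too.

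There are no isolated points, so
$$N(U\times W,V\times W')=N(U,V)\cap N(W,W')$$
is infinite. It remains to find a positive element. Take any $n$ in this set, and consider the nonempty open box
$$O=(U\times W)\cap(\sigma\times T)^{-n}(V\times W').$$
By what we have just proved, $N(O,O)$ is infinite. It is symmetric, hence unbounded above. Finally, $n+N(O,O)\subset N(U\times W,V\times W')$. So $X\times Z$ is transitive.

**$X\times Y$ is not transitive.** Consider the nonempty open sets
$$U=\{u\in X:u(0)>0\},\quad V=\{y\in Y:y(0)>\tfrac12\},\quad V'=\{y\in Y:y(g_0)>0\}.$$
Let $n\in N(U,U)$. The orbit of $\xi$ is dense, so $\xi(a)>0$ and $\xi(a+n)>0$ for some $a$. By (10), $\|n\|<\frac12$. Every $y\in V$ then has $y(n)>0$, and so $y(n+g_0)=0$ by (7). Thus $\sigma^ny\notin V'$. We conclude that
$$N(U\times V,\,U\times V')=\emptyset .$$
Hence $X$ is not strongly scattering.

**The two choices of $\xi$.** Choose $c\in(0,\frac14)$ outside the countable set $\{\|n\|:n\in\mathbb Z\}$. The indicator function of $\{n:\|n\|<c\}$ is $\|\cdot\|$-continuous and satisfies (10). This gives a subshift of $\{0,1\}^{\mathbb Z}$.

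Alternatively, take $\xi(n)=\max(0,1-4\|n\|)$. Every $u\in X$ then satisfies
$$|u(a+n)-u(a)|\le4\|n\|\qquad(a,n\in\mathbb Z).$$
So $X$ is uniformly rigid, and the shift extends to a continuous action of $G$ as in §4.4. Since $\|g_0\|=1$, the identity (7) also holds on $X$. The argument given for $Y$ now shows that $X$ is proximal.

If $\xi(n)>0$, then $\sup_a|\xi(a+n)-\xi(a)|\le4\|n\|=1-\xi(n)$. Passing to limits gives
$$\sup_a|u(a)-\xi(a)|\le1-u(0)\qquad(u\in X,\ u(0)>0).$$
So $\xi$ is an equicontinuity point, and $X$ is almost equicontinuous. ∎

## 6. Proof of Theorem C

Let $\Gamma$ be arbitrary again. By (F1) and Baire's theorem, there is $g\in G\setminus\iota(\Gamma)$ with $\|g-\iota g_0\|<\frac12$. Put
$$O_i=\{x\in\Gamma:\|\iota x-g\|<1/(2i)\}.$$

For $m\in\Gamma$, the open ball of radius $1/(2i)$ about $g+\iota m$, with $0$ removed, is a nonempty open subset of $G$. By Lemma 4, every finite colouring of $\Gamma$ has two elements of the same colour whose difference lies in $(O_i+m)\setminus\{0\}$.

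The space of $i$-colourings of $\Gamma$ is compact. So there is a finite $S_i\subset O_i$ with the following property: for every $m\in\{g_1,\dots,g_i\}$ and every $i$-colouring, two elements of the same colour have their difference in $(S_i+m)\setminus\{0\}$.

Let $S=\bigcup_iS_i$. Every neighbourhood of $g$ contains $\iota s$ for all but finitely many $s\in S$. Also, $\|s-g_0\|<1$ for every $s\in S$.

**Topological recurrence.** Let $W$ be a nonempty open subset of a minimal $\Gamma$-system. As in §5, there is a finite colouring of $\Gamma$ in which every difference of two elements of the same colour is a return time of $W$. For each $m$, one such difference lies in $(S+m)\setminus\{0\}$.

**Failure of measurable recurrence.** Fix $m\in\Gamma$. The element $g+\iota m$ is nonzero, so it moves some point of $Y$. By joint continuity, there is a nonempty open $W\subset Y$ such that $W\cap\sigma^{-n}W=\emptyset$ for all but finitely many $n\in S+m$. We have $\mu(W)>0$.

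Let $E$ be the finite set of nonzero exceptions. In the Bernoulli system $\{0,1\}^\Gamma$, the cylinder
$$W'=\{u:u(0)=1,\ u(n)=0\text{ for all }n\in E\}$$
has positive measure and has no return time in $E$. In the product system, $W\times W'$ therefore has positive measure and no return time in $(S+m)\setminus\{0\}$. This proves (1) of the theorem.

For the remaining claims we use the following fact. If $L\subset Y$ is Borel, then for some $y\in Y$ the set $A(y,L)=\{x:\sigma^xy\in L\}$ has $d^*(A(y,L))\ge\mu(L)$. This follows by applying Fatou's lemma to averages along a Følner sequence.

**Sumsets.** By ergodicity and (8), $\mu(\{\mathbf0\})=0$. Choose a compact $L\subset Y\setminus\{\mathbf0\}$ with $\mu(L)>1-\varepsilon$. Choose $y$ so that $A=A(y,L)$ has $d^*(A)>1-\varepsilon$.

The set $\iota(S)\cup\{g\}$ is compact. So $L'=(\iota(S)\cup\{g\})L$ is compact, and it omits the fixed point $\mathbf0$. Clearly $A+S\subset A(y,L')$.

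Suppose that $A+S$ is piecewise syndetic. Then there is a finite union $L''$ of shifts of $L'$ such that $A(y,L'')$ contains a translate of every finite subset of $\Gamma$. By compactness, $\bigcap_{x\in\Gamma}\sigma^{-x}L''$ is nonempty. This set is closed and invariant and omits $\mathbf0$, contradicting (F2). This proves (2) of the theorem.

**Difference sets.** If $y\in D$ and $s\in S$, then $y(g_0)=0$ by (7), so $y(s)\le\|s-g_0\|<1$. Thus $D\cap\sigma^{-s}D=\emptyset$. Every set $A'=A(y,D)$ therefore satisfies $(A'-A')\cap S=\emptyset$.

By (8), we can choose $y$ with $d^*(A')\ge(1-\delta)c_0$. When $\Gamma$ has unbounded exponent, we can choose $\delta$ and $c_0$ in §4.1 so that this exceeds $\frac12-\varepsilon$. ∎
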